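\documentclass[10pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\tube}{\mathcal{T}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Int}{int}

\title{Non-unique admissible weak solutions of the compressible\\
Navier--Stokes equations with degenerate viscosities}
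\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the unforced three-dimensional compressible Navier--Stokes equations with viscosities that vanish at vacuum. We show that arbitrarily close to the rest state there are initial data with infinitely many global weak solutions. These solutions obey the energy inequality between any two times and, for power laws satisfying the Bresch--Desjardins relation, the Bresch--Desjardins entropy inequality. The construction needs no relation between the two viscosities. It also gives global solutions obeying the energy inequality for a set of large data which accumulates, in a topology weaker than that of the energy, at every smooth datum with positive density. The proof is an intermittent convex integration scheme in which thin pipes are evacuated and the stress is carried by light packets of fluid moving inside them.
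\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the barotropic compressible Navier--Stokes equations for a density $\rho$ and a velocity $u$ on $\T^3=\R^3/\mathbb Z^3$:
\begin{subequations}\label{eq:cns}
\begin{align}
\partial_t\rho+\Div(\rho u)&=0\,,\label{eq:mass}\\
\partial_t(\rho u)+\Div(\rho u\otimes u)+\nabla\rho^\gamma&=\Div S\,,\qquad S=2\mu(\rho)Du+\lambda(\rho)(\Div u)\Id\,.\label{eq:momentum}
\end{align}
\end{subequations}
We write $(\nabla u)_{ik}=\partial_ku_i$, and $Du$ and $Au$ are the symmetric and antisymmetric parts of $\nabla u$. Throughout, $\gamma>1$, the viscosities $\mu,\lambda$ are smooth on $(0,\infty)$, and for some $\alpha>0$
\begin{equation}\label{eq:visc}
\mu>0\,,\qquad 2\mu+3\lambda\ge0\,,\qquad \mu(\rho)+|\lambda(\rho)|\le C\rho^\alpha\quad\text{for }0<\rho\le1\,.
\end{equation}
Laws of this kind arise in viscous shallow water models and in the isentropic reduction of the viscosities given by kinetic theory. The model case is $\mu=\rho$, $\lambda=0$.

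For constant viscosities, global weak solutions were constructed by Lions \cite{Lions} and by Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP}. Their arguments use an $L^2$ bound on $\nabla u$, which is lost under \eqref{eq:visc}. The degenerate theory rests instead on a second entropy, found by Bresch and Desjardins \cite{BD03,BD07}, which is available when $\lambda=2(\rho\mu'-\mu)$. Mellet and Vasseur \cite{MV} proved a compactness theorem in this setting. Global weak solutions were then obtained by Vasseur and Yu \cite{VY} and by Li and Xin \cite{LX}; see also \cite{LV,BVY}. Whether weak solutions in this class are unique has remained open. Without the Bresch--Desjardins relation, no general large-data existence theorem is known in three dimensions.

\subsection{Energy and the Bresch--Desjardins entropy}
Smooth solutions with positive density satisfy $\frac{d}{dt}E+\D=0$, where
\[
E=\int_{\T^3}\frac12\rho|u|^2+\frac{\rho^\gamma}{\gamma-1}\,dx\,,\qquad \D=\int_{\T^3}2\mu|Du|^2+\lambda(\Div u)^2\,dx\,.
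\]
By the \emph{BD case} we mean the power laws
\begin{equation}\label{eq:BDcase}
\mu=\nu\rho^\alpha\,,\qquad\lambda=2(\alpha-1)\mu\,,\qquad \nu>0\,,\quad\alpha\ge\tfrac23\,.
\end{equation}
In the BD case smooth solutions also satisfy $\frac{d}{dt}\B+\D_B=0$ \cite{BD07}, where
\[
\B=\int_{\T^3}\frac12\Big|\sqrt\rho\,u+\frac{2\nabla\mu(\rho)}{\sqrt\rho}\Big|^2+\frac{\rho^\gamma}{\gamma-1}\,dx\,,\qquad
\D_B=\int_{\T^3}2\mu|Au|^2+2\gamma\rho^{\gamma-2}\mu'(\rho)|\nabla\rho|^2\,dx\,.
\]
For weak solutions these identities are replaced by inequalities, which play the role of Leray's energy inequality. \emph{Do the two inequalities select a unique solution?} They do not.

\begin{theorem}\label{thm:rough}
Assume \eqref{eq:visc}. Arbitrarily close to the rest state $(\rho,u)=(1,0)$ there are initial data for which \eqref{eq:cns} has infinitely many global weak solutions obeying the energy inequality between any two times. In the BD case they also obey the Bresch--Desjardins inequality. They have bounded density and satisfy
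\[
\sqrt\rho\in C_tH^1_x\,,\qquad\sqrt\rho\,u\in C_tL^2_x\,,\qquad\sqrt{\mu(\rho)}\,\nabla u\in C_tL^2_x\,.
\]
\end{theorem}

\subsection{Definition of weak solution}
Fix once and for all an exponent
\[
0<\beta<\tfrac16\min\{\alpha,1\}\,.
\]
It may be taken as small as one likes, and a smaller $\beta$ gives a stronger result. Since $u$ need not be integrable near vacuum, its gradient is defined through the product rule, as in \cite{LX,LV}.

\begin{definition}\label{def:state}
A \emph{state} is a pair $U=(\rho,u)$ on $\T^3$ such that $\rho\in L^\infty$, $\rho>0$ almost everywhere, $\rho^\beta\in H^1$, $\sqrt\rho\,u\in L^2$, and there is a matrix field, denoted $\nabla u$, with $\rho^{2\beta}\nabla u\in L^2$ and
\begin{equation}\label{eq:product}
\nabla(\rho^au)=\rho^a\nabla u+u\otimes\nabla\rho^a\quad\text{in distributions, for all }a\ge\tfrac12+\beta\,.
\end{equation}
Let $\X$ be the set of states, and $\X_M$ the set of those with $\rho\le M$. We use the two distances
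\begin{align*}
\dd_0(U,U')&=\|\rho^\beta-(\rho')^\beta\|_{H^1}+\|\rho^{2\beta}\nabla u-(\rho')^{2\beta}\nabla u'\|_{L^2}+\|\rho u-\rho'u'\|_{L^1}\,,\\
\dd(U,U')&=\dd_0(U,U')+\|\sqrt\rho\,u-\sqrt{\rho'}\,u'\|_{L^2}\,.
\end{align*}
\end{definition}

Every term in \eqref{eq:product} is integrable, and the identity determines $\nabla u$ almost everywhere.

\begin{definition}\label{def:weak}
A \emph{weak solution} on an interval $I$ is a $\dd$-continuous map $U:I\to\X$, with $\|\rho(t)\|_{L^\infty}$ locally bounded, which satisfies \eqref{eq:cns} in distributions. A weak solution on $[t_0,T)$ is \emph{admissible} if
\begin{equation}\label{eq:EI}
E(t)+\int_s^t\D\le E(s)\qquad\text{for all }t_0\le s\le t<T
\end{equation}
and, in the BD case, also
\begin{equation}\label{eq:BDI}
\B(t)+\int_{t_0}^t\D_B\le\B(t_0)\qquad\text{for all }t_0\le t<T\,.
\end{equation}
\end{definition}

\begin{remark}
In the BD case, \eqref{eq:product} with $a=\alpha$ gives the usual interpretation of the viscous terms. The regularity in Definition~\ref{def:weak} is stronger than that provided by the energy and the entropy.
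\end{remark}

The following lemma is proved in Appendix~\ref{app:cont}. Here and below, statements about $\B$ and $\D_B$ refer to the BD case.

\begin{lemma}[Continuity]\label{lem:cont}
On $\X_M$, the fields $\rho$, $\rho u$, $\rho u\otimes u$, $\rho^\gamma$, $S$ are $\dd$-continuous with values in $L^1$. The functional $E$ is $\dd$-continuous, and $\D$, $\D_B$, $\B-E$ are $\dd_0$-continuous. A $\dd$-Cauchy sequence in $\X_M$ converges in $\X_M$ provided that the limit of its densities is positive almost everywhere.
\end{lemma}

\subsection{Results and main ideas}
Theorem~\ref{thm:rough} is part (i) of the next theorem, applied to the rest state.

\begin{theorem}[Non-uniqueness]\label{thm:main}
Assume \eqref{eq:visc}. Let $U_0=(\rho_0,u_0)$ be smooth with $\rho_0>0$, and let $\varepsilon>0$.
\begin{enumerate}
\item[(i)] Let $\bar U$ be a smooth solution with positive density on $[0,T)$, $T\le\infty$, with $\bar U(0)=U_0$. There are $t_0\in(0,\min\{\varepsilon,T\})$ and a state $U_*$ with $\dd(U_*,U_0)\le\varepsilon$ such that infinitely many admissible weak solutions on $[t_0,T)$ start from $U_*$. They all coincide with $\bar U$ for $t\ge\varepsilon$.
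\item[(ii)] Without any assumption on the evolution of $U_0$, there is a state $U_*$ with $\dd_0(U_*,U_0)\le\varepsilon$ such that infinitely many admissible weak solutions on $[0,\infty)$ start from $U_*$.
\end{enumerate}
\end{theorem}

Part (ii) gives global admissible solutions with large data for every law satisfying \eqref{eq:visc}. The energy of $U_*$ may there be much larger than that of $U_0$. If admissibility is dropped, the datum can be prescribed exactly, as in Wiedemann's theorem for the Euler equations \cite{W}.

\begin{theorem}[Global existence]\label{thm:exist}
Assume \eqref{eq:visc}. Every smooth datum with positive density admits infinitely many weak solutions on $[0,\infty)$ with $\sup_tE<\infty$ and $\int_0^\infty\D<\infty$.
\end{theorem}

Both theorems follow from a flexibility statement. A \emph{subsolution} on an open interval $I$ is a smooth triple $(\rho,u,R)$ on $I\times\T^3$, with $\rho>0$ and $R$ symmetric and positive definite, which solves
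\begin{equation}\label{eq:sub}
\partial_t\rho+\Div(\rho u)=0\,,\qquad
\partial_t(\rho u)+\Div(\rho u\otimes u+R)+\nabla\rho^\gamma=\Div S\,.
\end{equation}
For a positive semidefinite field $R$ we write $\|R(t)\|=\int_{\T^3}\tr R(t,x)\,dx$. This is equivalent to its $L^1$ norm.

\begin{theorem}[Flexibility]\label{thm:flex}
Let $(\bar\rho,\bar u,\bar R)$ be a subsolution on $I$, let $\eta:I\to(0,\infty)$ be continuous, and let $t_*\in I$. There are infinitely many weak solutions $U$ on $I$, all equal to one another for $t\le t_*$, such that at every $t\in I$
\begin{gather}
\dd_0(U,\bar U)\le\eta\,,\qquad\|\rho\|_{L^\infty}\le\|\bar\rho\|_{L^\infty}+\eta\,,\label{eq:flex1}\\
E(U)=E(\bar U)+\tfrac12\|\bar R\|\,,\qquad\|\sqrt\rho\,u-\sqrt{\bar\rho}\,\bar u\|_{L^2}\le C\|\bar R\|^{1/2}\,.\label{eq:flex2}
\end{gather}
The constant $C$ is absolute.
\end{theorem}

\begin{remark}[Scope]
The data in Theorem~\ref{thm:main} are produced by the construction and are rough. We do not prove that every datum has an admissible solution, and the solutions of Theorem~\ref{thm:exist} are not claimed to be admissible. The solutions of \cite{VY} enjoy the further Mellet--Vasseur bound $\rho(1+|u|^2)\log(1+|u|^2)\in L^\infty_tL^1_x$, and those of \cite{LV,BVY} are renormalized in the velocity. We claim neither property, and uniqueness in these smaller classes remains open. Theorem~\ref{thm:flex} does show that compactness requires some such extra information: bounds on $E$, $\D$, $\B$ and $\D_B$ alone allow weak solutions to converge to a pair which is not a solution.
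\end{remark}

Convex integration entered fluid mechanics with De Lellis and Sz\'ekelyhidi, to whom we owe the use of subsolutions to produce wild data \cite{DS10}. Buckmaster and Vicol \cite{BV} introduced intermittency to treat the incompressible Navier--Stokes equations, outside the Leray class. Non-uniqueness within that class has been approached by other methods: see \cite{ABC} with a force, and the preprints \cite{HWY,HQSZ} without one. For compressible flow, Li, Qu, Zeng and Zhang \cite{LQZZ} treated fractional viscosity. Recently Huang and Zhou \cite{HZ} proved non-uniqueness for constant Newtonian viscosity. Their solutions leave the rest state, and so cannot obey the energy inequality. For the inhomogeneous incompressible system see \cite{Li}, where no energy inequality is imposed. To our knowledge, Theorem~\ref{thm:main} is the first non-uniqueness result for admissible solutions of an unforced compressible Navier--Stokes system with Newtonian viscosity.

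Our starting point is the work of Beekie and Novack \cite{BN} on the Euler-$\alpha$ equations. They close a convex integration scheme in an energy space containing a full derivative. To do so they measure the stress in $L^1$ and concentrate the perturbation on thin Mikado pipes \cite{DSz,MS} which are carried by the Lagrangian flow of the previous step. The linear errors, and the interactions between pipes, are then small because they live on thin sets. We follow this plan, but the usual Mikado flow has far too much shear for $\D$ to stay finite. We therefore put the pipe in the \emph{density}. Curves in three dimensions have zero capacity, so a thin pipe can be almost emptied at a negligible cost in $\|\nabla\rho^\beta\|_{L^2}$. Inside it the viscosity is negligible. A small packet of fluid can then oscillate along the pipe at very high speed, as a rigid body, with almost no dissipation. The momentum flux of many such packets cancels the stress. Travelling blobs were used as building blocks in \cite{BCV,BCK}.

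Two further points need attention. First, the continuity equation must hold exactly. We split the fluid into finitely many components, move each by its own flow, as in Brenier's generalized flows \cite{Br}, and take the mass average. Second, there is no free pressure, and packets can only produce positive stresses. An error which is small in $L^1$ is therefore not automatically acceptable. We dominate bounded errors on thin sets by positive divergence-free tensors; a majorant of this type is also used in \cite{HZ}. The large forces which drive the packets are written directly as divergences of small positive tensors.

\section{Convex Integration Scheme}

The iteration rests on the following step.

\begin{proposition}\label{prop:main}
Let $(\rho,u,R)$ be a subsolution on $I$. Let $J\subset I$ be a compact interval, $\chi\in C_c^\infty(\Int J;[0,1])$, and $\eta>0$. There is a subsolution $(\hat\rho,\hat u,\hat R)$ on $I$ which equals $(\rho,u,R)$ for $t\notin J$ and satisfies, for $t\in J$,
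\begin{subequations}\label{eq:step}
\begin{gather}
\dd_0(\hat U,U)\le\eta\,,\qquad\|\hat\rho\|_{L^\infty}\le\|\rho\|_{L^\infty}+\eta\,,\label{eq:stepa}\\
E(\hat U)+\tfrac12\|\hat R\|=E(U)+\tfrac12\|R\|\,,\label{eq:stepb}\\
\|\hat R\|\le\big(\tfrac54-\tfrac12\chi^2\big)\|R\|\,,\qquad
\|\sqrt{\hat\rho}\,\hat u-\sqrt\rho\,u\|_{L^2}^2\le2\|R\|\,.\label{eq:stepc}
\end{gather}
\end{subequations}
\end{proposition}

We first deduce the theorems from it.

\begin{proof}[Proof of Theorem~\ref{thm:flex}]
\emph{Step 1: one solution.} Choose compact intervals $J_q\subset\Int J_{q+1}$, $q\ge0$, which exhaust $I$. Choose $\chi_q\in C_c^\infty(\Int J_q;[0,1])$ with $\chi_{q+1}=1$ on $J_q$. Starting from the given subsolution, obtain $(U_{q+1},R_{q+1})$ from $(U_q,R_q)$ by Proposition~\ref{prop:main}, with $J_q$, $\chi_q$ and the tolerance
\begin{equation}\label{eq:etaq}
\eta_q=\min\Big\{2^{-q-1}\min_{J_q}\eta\,,\ 4^{-q}\min_{l\le q}\ \min_{J_l\times\T^3}\rho_l^\beta\Big\}\,.
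\end{equation}
Fix $t$, and let $q(t)$ be the first index with $t\in J_{q(t)}$. The earlier steps change nothing at time $t$. Step $q(t)$ multiplies $\|R(t)\|$ by at most $5/4$, and each later step multiplies it by at most $3/4$. By \eqref{eq:step}, $\|R_q\|\to0$ and $U_q$ is $\dd$-Cauchy, both locally uniformly in time. Summing the increments gives the three inequalities in \eqref{eq:flex1}--\eqref{eq:flex2}.

Let $\rho$ be the limit density. If $t\in J_l$, then \eqref{eq:etaq} gives
\[
\|\rho^\beta(t)-\rho_l^\beta(t)\|_{L^2}\le2\cdot4^{-l}\min_x\rho_l^\beta(t,x)\,.
\]
Hence $|\{\rho(t)=0\}|\le4\cdot16^{-l}$ for all large $l$, and $\rho(t)>0$ almost everywhere. By Lemma~\ref{lem:cont}, $U_q$ converges to a $\dd$-continuous path $U$ in $\X$, and we may pass to the limit in \eqref{eq:sub} and \eqref{eq:stepb}. Thus $U$ is a weak solution satisfying \eqref{eq:flex1}--\eqref{eq:flex2}.

\emph{Step 2: branching.} Run the same iteration with $\eta/2$ in place of $\eta$, but now with \emph{decreasing} intervals $J_{q+1}\subset\Int J_q$ whose intersection is $\{t_*\}$, and with $\chi_q=1$ on $J_{q+1}$. Then $\|R_q\|\le(3/4)^q\|\bar R\|$ on $J_q$. As before, $U_q$ converges uniformly to a $\dd$-continuous path $U'$ in $\X$. Away from $t_*$ the sequence is locally eventually constant. So $U'$ is part of a subsolution $(U',R')$ on each component of $I\setminus\{t_*\}$, and
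\[
E(U')+\tfrac12\|R'\|=E(\bar U)+\tfrac12\|\bar R\|\,,\qquad\|R'\|\le\tfrac54\|\bar R\|\,,\qquad\lim_{t\to t_*}\|R'(t)\|=0\,.
\]
The three inequalities in \eqref{eq:flex1}--\eqref{eq:flex2} hold for $U'$, with $\eta/2$.

Put $\eta'=\min\{\eta/2,|t-t_*|\}$. Apply Step 1 to $(U',R')$ on the left component with tolerance $\eta'$, and on the right component with tolerance $\eta'/l$, $l\in\mathbb N$. All these solutions tend to $U'(t_*)$ in $\dd$ as $t\to t_*$. They therefore join to weak solutions $U^l$ on $I$ which satisfy \eqref{eq:flex1}--\eqref{eq:flex2} and agree for $t\le t_*$. If only finitely many $U^l$ were distinct, one of them would equal $U'$ for $t>t_*$. This is impossible, since $E(U^l)=E(U')+\frac12\|R'\|$ and $R'>0$ there.
\end{proof}

We shall use the inverse divergence of \cite{DS13}. For $f$ of zero mean and $g=\Delta^{-1}f$, set
\[
\mathcal Rf=\nabla g+\nabla g^T-\tfrac12(\Div g)\Id-\tfrac12\nabla^2\Delta^{-1}\Div g\,.
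\]
This tensor is symmetric and traceless, and $\Div\mathcal Rf=f$. The Calder\'on--Zygmund and Morrey inequalities give
\begin{equation}\label{eq:R}
\|\mathcal Rf\|_{L^\infty}\le C\|f\|_{L^4}\,.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Let $m_0=\rho_0u_0$, and let $m_1$ be the value of $\partial_t(\rho u)$ at $t=0$ dictated by \eqref{eq:momentum}. It has zero mean. The pair
\[
\rho^\flat=\rho_0-t\Div m_0-\tfrac12t^2\Div m_1\,,\qquad m^\flat=m_0+tm_1
\]
solves the continuity equation, and $\rho^\flat>0$ on some interval $[0,T_1]$. Let $\theta:\R\to[0,1]$ be smooth, equal to $1$ near $0$ and to $0$ for $t\ge T_1$. With $M=\int\rho_0$, define
\[
\bar\rho=\theta\rho^\flat+(1-\theta)M\,,\qquad
\bar\rho\bar u=\theta m^\flat+(1-\theta)\int m_0-\theta'\,\nabla\Delta^{-1}(\rho^\flat-M)\,.
\]
Then $\bar U$ is smooth on $[0,\infty)$, has positive density, solves \eqref{eq:mass}, and has constant total momentum. Its residual in \eqref{eq:momentum} has zero mean. Applying $-\mathcal R$ to the residual gives a smooth traceless $R_0$ such that $(\bar U,R_0)$ solves \eqref{eq:sub}. Moreover $R_0=0$ at $t=0$, and for $t\ge T_1$, where $\bar U$ is a constant state.

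Put $T'=2T_1$. For large $\Lambda$, the tensor $\bar R=R_0+\Lambda t(T'-t)\Id$ is positive definite on $(0,T')$. Apply Theorem~\ref{thm:flex} with $\eta=t(T'-t)$. The resulting solutions tend to $\bar U$ in $\dd$ at both endpoints. They attain the datum, and we continue them by the constant state.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In both cases we use a subsolution on an interval $(0,T')$ with stress
\[
\bar R=R_0+\tfrac23\Lambda(T'-t)\Id\,,\qquad\text{so that}\quad\tfrac12\|\bar R\|=\Lambda(T'-t)\,.
\]
In case (i), $\bar U$ is the given solution, $R_0=0$, $T'<\min\{\varepsilon,T\}$, and $\Lambda>0$ is small. In case (ii), $\bar U$, $R_0$ and $T'$ are those of the previous proof, and $\Lambda$ is large. Either way $\bar R>0$ and
\begin{equation}\label{eq:strict}
\frac{d}{dt}E(\bar U)+\D(\bar U)\le\frac\Lambda2\,,\qquad\frac{d}{dt}\B(\bar U)+\D_B(\bar U)\le\frac\Lambda2\qquad\text{on }(0,T')\,.
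\end{equation}
Fix a small $\tau\in(0,T'/2)$. Apply Theorem~\ref{thm:flex} with $t_*=2\tau$ and $\eta=\min\{\eta_1,T'-t\}$, and continue the solutions by $\bar U$ for $t\ge T'$. The set $\bar U([0,T'])$ is compact. By Lemma~\ref{lem:cont} we may therefore choose $\eta_1\le1$ so small that
\[
|\D(U)-\D(\bar U)|+|\D_B(U)-\D_B(\bar U)|\le\frac\Lambda4\,,\qquad|(\B-E)(U)-(\B-E)(\bar U)|\le\frac{\Lambda\tau}{16}\,.
\]
Since $E(U)=E(\bar U)+\Lambda(T'-t)$, \eqref{eq:strict} gives $\frac{d}{dt}E(U)+\D(U)\le-\Lambda/4$ on $(0,T')$. After $T'$ the solution is smooth. This proves \eqref{eq:EI} for all $0<s\le t$. Outside the BD case we take $t_0=2\tau$.

In the BD case let $f(t)=\B(U(t))+\int_\tau^t\D_B(U)$. On $[\tau,T']$ it differs by at most $\Lambda\tau/16$ from a function whose derivative is at most $-\Lambda/4$. After $T'$ it is constant. Hence $f(t)<f(\tau)$ for $t\ge2\tau$. Let $t_0$ be a maximum point of $f$ on $[\tau,2\tau]$. All the solutions agree on that interval, so one $t_0$ serves for all of them, and \eqref{eq:BDI} holds.

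Set $U_*=U(t_0)$. If $\tau$ and $\eta_1$ are small, then $\dd_0(U_*,U_0)\le\varepsilon/2$. In case (i), \eqref{eq:flex2} and the smallness of $\Lambda$ and $\tau$ give $\dd(U_*,U_0)\le\varepsilon$. In case (ii) we shift time by $t_0$.
\end{proof}

It remains to prove Proposition~\ref{prop:main}.

\section{Linear Algebra}

We need to split a positive stress along finitely many fixed directions. The lemma goes back to Nash \cite{Nash}; see also \cite{DSz}. A proof is included in Appendix~\ref{app:la}.

\begin{lemma}\label{lem:la}
Let $\mathcal K$ be a compact set of positive definite symmetric $3\times3$ matrices. There are unit vectors $\xi_1,\dots,\xi_n$ and smooth functions $\gamma_1,\dots,\gamma_n$ such that $H=\sum_i\gamma_i(H)^2\xi_i\otimes\xi_i$ for all $H\in\mathcal K$.
\end{lemma}

\section{Technical Preliminaries}

\subsection{Mixtures}

\begin{lemma}[Mass averages]\label{lem:mix}
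Let $(\rho_c,v_c)$ be a finite family of smooth solutions of the continuity equation. Assume that $\rho_c\ge0$, that $\rho_c^\beta$ is smooth, and that $\tilde\rho=\sum_c\rho_c>0$. Define
\[
\varphi_c=\frac{\rho_c}{\tilde\rho}\,,\quad\tilde u=\sum_c\varphi_cv_c\,,\quad A_c=\partial_tv_c+v_c\cdot\nabla v_c\,,\quad\Pi=\sum_c\rho_c(v_c-\tilde u)\otimes(v_c-\tilde u)\,.
\]
Then $(\tilde\rho,\tilde u)$ solves the continuity equation, and
\begin{gather}
\partial_t(\tilde\rho\tilde u)+\Div(\tilde\rho\tilde u\otimes\tilde u+\Pi)=\sum_c\rho_cA_c\,,\label{eq:mix1}\\
\tilde\rho|\tilde u|^2=\sum_c\rho_c|v_c|^2-\tr\Pi\,,\qquad0\le\tr\Pi\le\sum_c\rho_c|v_c-v|^2\quad\text{for every }v\in\R^3\,,\label{eq:mix2}\\
|\nabla\tilde\rho^\beta|\le\sum_c|\nabla\rho_c^\beta|\,,\qquad\tilde\rho^\beta|\nabla\varphi_c|\le\frac2\beta\sum_{c'}|\nabla\rho_{c'}^\beta|\,.\label{eq:mix3}
\end{gather}
\end{lemma}

\begin{proof}
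We have $\sum_c\rho_cv_c\otimes v_c=\tilde\rho\tilde u\otimes\tilde u+\Pi$. Summing the mass and momentum balances of the components gives the continuity equation and \eqref{eq:mix1}. Taking the trace, and recalling that the mean minimizes the quadratic deviation, gives \eqref{eq:mix2}. For \eqref{eq:mix3}, use
\[
|\nabla\rho_c|=\beta^{-1}\rho_c^{1-\beta}|\nabla\rho_c^\beta|\le\beta^{-1}\tilde\rho^{1-\beta}|\nabla\rho_c^\beta|
\quad\text{and}\quad
\nabla\varphi_c=\tilde\rho^{-1}(\nabla\rho_c-\varphi_c\nabla\tilde\rho)\,.\qedhere
\]
\end{proof}

\subsection{Inverse divergence with a sign}
For a symmetric tensor field $Z$, with operator norm $|Z|$, define
\[
[Z]=\sum_{i=1}^3\int_{\T^2}\max_{x_i}|Z|\,d\hat x_i\,,
\]
where $\hat x_i$ denotes the two coordinates other than $x_i$. Clearly $[Z]\le3\|Z\|_{L^\infty}$. The point is that $[Z]$ is also small if $Z$ is merely bounded and is supported near a curve.

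\begin{lemma}[Divergence-free majorant]\label{lem:major}
Let $Z$ be continuous and compactly supported in $\Int J\times\T^3$, and let $\eta_0>0$. There is a smooth symmetric $Q$, compactly supported in $\Int J\times\T^3$, with
\[
\Div Q=0\,,\qquad Q\ge|Z|\Id\,,\qquad\|Q(t)\|\le[Z(t)]+\eta_0\,.
\]
\end{lemma}

\begin{proof}
The function $\max_{x_i}|Z|$ is continuous in $(t,\hat x_i)$. Choose smooth $g_i(t,\hat x_i)$ with $0\le g_i-\max_{x_i}|Z|\le\eta_0/3$. Take $Q=\theta(t)\operatorname{diag}(g_1,g_2,g_3)$, where $\theta\in C_c^\infty(\Int J;[0,1])$ equals $1$ on the temporal support of $Z$.
\end{proof}

Fix a radial $\Psi\in C_c^\infty(B_1)$ with $\Psi\ge0$ and $\int\Psi(y)\,y\otimes y\,dy=\Id$. For $0<h<1/4$, $f\in\R^3$ and $F\ge|f|$, define a matrix-valued measure and a smooth vector field on $\T^3$ by
\begin{align*}
K[f,F]&=h\int\Psi(y)(F-f\cdot y)\,y\otimes y\int_0^1\delta_{shy}\,ds\,dy\,,\\
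G[f,F](x)&=h^{-3}\,\Psi\Big(\frac xh\Big)\Big(f\cdot\frac xh-F\Big)\frac xh\,.
\end{align*}
Both are linear in $(f,F)$.

\begin{lemma}[Spreading a point force]\label{lem:point}
The measure $K[f,F]$ is positive semidefinite, its trace has mass $3hF$, and
\[
f\delta_0=-\Div K[f,F]+G[f,F]\,.
\]
\end{lemma}

\begin{proof}
The first two claims follow from $F-f\cdot y\ge0$ on $B_1$ and from the vanishing of the odd moments of $\Psi$. For a test field $\phi$,
\[
\langle K[f,F],\nabla\phi\rangle=\int\Psi(y)(F-f\cdot y)\,y\cdot\big(\phi(hy)-\phi(0)\big)\,dy=-\langle G[f,F],\phi\rangle+f\cdot\phi(0)\,.\qedhere
\]
\end{proof}

\section{Construction of the Perturbation}

Fix the data of Proposition~\ref{prop:main} and a small number $\eta_0\in(0,1)$. We write $C_*$ for constants which depend only on $(\rho,u,R)$, $J$, $\chi$, $\beta$ and the constitutive laws. The parameters
\begin{equation}\label{eq:order}
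\ell\,,\ h\,,\ N\,,\ P\,,\ k\,,\ r\,,\ r'\,,\ \omega\,,\ \delta
\end{equation}
are chosen in this order, each in terms of $\eta_0$ and its predecessors. The requirements are collected in Section~\ref{ss:param}. Constants $C$ and $O(\cdot)$ may depend on the choices up to and including $k$, but not on $r,r',\omega,\delta$. All estimates are uniform in $t\in J$.

Choose a compact interval $J_1$ with $\supp\chi\subset J_1\subset\Int J$, and a time $t_1\in J_1$. Let $X(t,y)$ be the flow of $u$ with $X(t_1,y)=y$, and let $\sigma=\rho(t_1)$. A smooth family of diffeomorphisms $Y(t,\cdot)$ and a density $\sigma'$ of labels produce the solution
\begin{equation}\label{eq:push}
\Big(\frac{\sigma'}{\det\nabla Y}\circ Y^{-1},\ \partial_tY\circ Y^{-1}\Big)
\end{equation}
of the continuity equation. For $(Y,\sigma')=(X,\sigma)$ this is $(\rho,u)$.

We aim to remove the stress $\Sigma=\frac12\chi^2R$. Apply Lemma~\ref{lem:la} to the values of $H=\frac12\det\nabla X\,(\nabla X)^{-1}(R\circ X)(\nabla X)^{-T}$ on $J\times\T^3$, and set $a_i=\chi\gamma_i(H)$. Then
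\begin{equation}\label{eq:decomp}
\Sigma\circ X=\frac1{\det\nabla X}\sum_{i=1}^na_i^2\,(\nabla X\xi_i)\otimes(\nabla X\xi_i)\,.
\end{equation}

\subsection{Trajectories of the packets}
Let $\Omega=\T^3\times\{1,\dots,n\}\times(\R/2\pi\mathbb Z)$, and let $\mathbb E$ be the uniform average over $\Omega$. To a point $(y,i,s_0)\in\Omega$ we attach the curve
\[
B(t,s)=X\big(t,\ y+\ell\,a_i(t,y)\,\xi_i\sin(s+s_0)\big)\,.
\]
For $\ell\le1$ we have $|\partial_s^2B|\le C_0\chi(t)$, with $C_0\le C_*$. Given $N$ points $(y_j,i_j,s_j)\in\Omega$ with curves $B_j$, set
\[
\kappa=\frac{2n}{N\ell^2}\,,\qquad f_j=\kappa\,\partial_s^2B_j\,,\qquad F=C_0\kappa\chi(t)\,,\qquad L=\ell\Big(1+\max_i\|a_i\|_{L^\infty}\Big)\,,
\]
and let $\Gamma_j=\{y_j+z\xi_{i_j}:|z|\le2L\}$.

\begin{lemma}[Calculating the averages]\label{lem:avg}
One can choose $\ell$, $h$, $N$ and the points so that $L<1/8$, the segments $\Gamma_j$ are pairwise disjoint, and for all $(t,s)\in J\times\R$
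\begin{gather}
\Big\|\sum_jG[f_j,F](\cdot-B_j)-\Div\Sigma\Big\|_{L^\infty}\le\eta_0\,,\label{eq:avg1}\\
\Big|\sum_j\kappa|\partial_sB_j|^2-\|\Sigma\|\Big|\le\eta_0\,,\qquad3NhF\le\eta_0\,.\label{eq:avg2}
\end{gather}
\end{lemma}

\begin{proof}
Consider the measures
\[
\pi_\ell=\mathbb E\,\delta_B\,,\qquad\Sigma_\ell=2n\ell^{-2}\,\mathbb E\,[\partial_sB\otimes\partial_sB\,\delta_B]\,.
\]
They do not depend on $s$, because we average over $s_0$. For small $\ell$ the map $y\mapsto B$ is a diffeomorphism, so both have smooth densities. After a change of variables, the density of $\Sigma_\ell$ is smooth in $\ell$ up to $\ell=0$. The average of $2\cos^2$ is $1$, so by \eqref{eq:decomp} its value at $\ell=0$ is $\Sigma$. We fix $\ell$ so small that $L<1/8$ and $\|\Sigma_\ell-\Sigma\|_{C^1}$ is much smaller than $\eta_0$.

For a test field $\phi$, integration by parts in $s_0$ gives
\[
\mathbb E[\partial_s^2B\cdot\phi(B)]=-\mathbb E[\partial_sB\otimes\partial_sB:\nabla\phi(B)]\,.
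\]
In other words, $2n\ell^{-2}\mathbb E[\partial_s^2B\,\delta_B]=\Div\Sigma_\ell$. Therefore
\begin{multline}\label{eq:meanforce}
2n\ell^{-2}\,\mathbb E\,G[\partial_s^2B,C_0\chi](x-B)\\
=\int\Psi(y)\,y\,\Big(y\cdot\Div\Sigma_\ell(x-hy)-2n\ell^{-2}C_0\chi\,\pi_\ell(x-hy)\Big)dy\,.
\end{multline}
As $h\to0$ the right side tends uniformly to $\Div\Sigma_\ell(x)$, by the moment conditions on $\Psi$. Also $3NhF\le6nC_0\ell^{-2}h$, whatever the value of $N$. This fixes $h$.

Now take $N$-point empirical measures which converge weakly to the uniform measure on $\Omega$. The sum in \eqref{eq:avg1} is the empirical version of the left side of \eqref{eq:meanforce}. The sum in \eqref{eq:avg2} is the empirical version of $\|\Sigma_\ell\|$. As $(t,s,x)$ varies, the integrands form a compact family in $C(\Omega)$, so the convergence is uniform. For large $N$ we obtain the estimates with strict inequality.

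Finally, $\Gamma_j$ meets $\Gamma_{j'}$ only if $y_j-y_{j'}$ lies in a parallelogram, which is a null set of $\T^3$. An arbitrarily small change of the $y_j$ makes the segments disjoint.
\end{proof}

The $j$th packet will follow the path $b_j(t)=B_j(t,\omega t)$. From now on $B_j$, its derivatives and $f_j$ are evaluated at $s=\omega t$. For $\omega\ge1$,
\begin{equation}\label{eq:bj}
\dot b_j=\omega\,\partial_sB_j+O(1)\,,\qquad\ddot b_j=\omega^2\partial_s^2B_j+O(\omega)\,.
\end{equation}
For $t\notin J_1$ we have $b_j=X(t,y_j)$ and $\partial_sB_j=f_j=F=0$.

\subsection{Intermittent vacuum pipes}
Let $e(x)=\exp(-1/x)$ for $x>0$ and $e(x)=0$ otherwise. Put $\Theta(x)=e(x)/(e(x)+e(1-x))$. Then $\Theta=0$ on $(-\infty,0]$, $\Theta=1$ on $[1,\infty)$, and both $\Theta^\beta$ and $(1-\Theta)^\beta$ are smooth.

Near $\Gamma_j$ write $y=y_j+z\xi_{i_j}+y_\perp$ with $y_\perp\perp\xi_{i_j}$, and define
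\[
q_j(y)=\Theta\Big(\frac1k\log\frac r{|y_\perp|}\Big)\,\Theta\Big(2-\frac{|z|}L\Big)\,,\qquad\psi_j=\Theta(q_j)\,.
\]
The function $\psi_j$ is smooth and supported in $\{|y_\perp|\le r,\ |z|\le2L\}$. It equals $1$ on the \emph{core}
\[
\mathcal C_j=\{|y_\perp|\le re^{-k},\ |z|\le L\}\,.
\]
Since $\int_{re^{-k}}^r(k\varrho)^{-2}\varrho\,d\varrho=1/k$, we have
\begin{equation}\label{eq:cap}
\|\nabla q_j\|_{L^2}\le C_*k^{-1/2}+Cr\,,\qquad\|\nabla q_j\|_{L^\infty}\le C/r\,.
\end{equation}
We take $r$ so small that the $(3P+2)r$-neighborhoods of the segments $\Gamma_j$ are disjoint embedded tubes. Let $\tube(t)$ be the image of their union under $X(t,\cdot)$. It is covered by $C/r$ balls of radius $Cr$. Hence
\begin{equation}\label{eq:thin}
|\tube(t)|\le Cr^2\,,\qquad[Z]\le Cr\|Z\|_{L^\infty}\quad\text{whenever }\supp Z\subset\overline{\tube(t)}\,.
\end{equation}

\subsection{Definition of and estimates on the perturbation}
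We need the following auxiliary objects.
\begin{itemize}
\item Unit vectors $e_j\perp\xi_{i_j}$.
\item Cutoffs $\theta_1,\dots,\theta_P\in C_c^\infty(\Int J;[0,1])$, equal to $1$ on $J_1$, such that the sets $\{0<\theta_p<1\}$ are pairwise disjoint.
\item The time change $\tau(t)=t+\theta_0(t)(t_1-t)$, where $\theta_0\in C_c^\infty(\Int J;[0,1])$ equals $1$ on $J_1$. We fix $\theta_0$ in terms of $J$ and $J_1$ alone.
\item A probability density $\vartheta\in C_c^\infty(B_1)$ with $\vartheta^\beta$ smooth. We put $\vartheta_{r'}=(r')^{-3}\vartheta(\cdot/r')$ and $\sigma_j=\kappa\omega^{-2}\vartheta_{r'}(\cdot-y_j)$.
\end{itemize}
We split the fluid into the following components, where $1\le j\le N$ and $1\le p\le P$.
\begin{center}
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{lll}
\hline
component & density of labels & flow\\
\hline
floor & $\delta\sigma$ & $X(t,y)$\\
ambient fluid & $(1-\delta)\big(1-\sum_j\psi_j\big)\sigma$ & $X(t,y)$\\
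evacuated part $(j,p)$ & $P^{-1}\big((1-\delta)\psi_j\sigma-\sigma_j\big)$ & $X\big(t,\ y+3rp\,\theta_p(t)e_j\big)$\\
packet $j$ & $\sigma_j$ & $b_j(t)+X(\tau(t),y)-X(\tau(t),y_j)$\\
\hline
\end{tabular}
\end{center}
Denote the label densities and flows by $\sigma_c$ and $Y_c$, and define $(\rho_c,v_c)$ by \eqref{eq:push}. We write $(\rho_j,v_j)$ for the $j$th packet. The $\sigma_c$ add up to $\sigma$. Outside a compact subset of $\Int J$, all the $Y_c$ equal $X$.

The point $b_j(t)$ is the image under $X(t,\cdot)$ of a point of $\Gamma_j$ with $|z|\le L-\ell$. The density $\rho_j(t)$ is supported within $C_*r'$ of $b_j(t)$. We take $r'\le r$ so small that
\begin{equation}\label{eq:inside}
\supp\sigma_j\subset\Int\mathcal C_j\,,\qquad\supp\rho_j(t)\subset X(t,\Int\mathcal C_j)\,.
\end{equation}
We then take $\omega\ge1/r$ so large that
\begin{equation}\label{eq:omega}
\sigma_j\le\frac\sigma4\,,\qquad\rho_j\le\frac{\eta_0}2\,,\qquad|\nabla\sigma_j|+|\nabla\rho_j^\beta|\le1\,,\qquad\omega^{-1}(r')^{-3}\le1\,.
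\end{equation}
This is possible because $\sigma_j$ and $\rho_j$ carry the factor $\omega^{-2}$. Lastly, we take $\delta\le1/2$ with
\begin{equation}\label{eq:delta}
\omega^2\delta\le1\,,\qquad\omega\,\delta^\beta\le1\,.
\end{equation}
Each $\rho_c$ is now nonnegative, each $\rho_c^\beta$ is smooth, and $\sum_c\rho_c\ge\delta\rho>0$. Let $\tilde\rho$, $\tilde u$, $\Pi$ be given by Lemma~\ref{lem:mix}. Then
\begin{equation}\label{eq:local}
(\tilde\rho,\tilde u,\Pi)=(\rho,u,0)\quad\text{outside }\tube(t)\,,\text{ and for $t$ outside a compact subset of }\Int J\,.
\end{equation}

For $t\in J_1$ the picture is simple. Since $\tau=t_1$ and $X(t_1,y)=y$, each packet translates rigidly:
\begin{equation}\label{eq:rigid}
\rho_j=\kappa\omega^{-2}\vartheta_{r'}(x-b_j(t))\,,\qquad v_j=\dot b_j(t)\qquad(t\in J_1)\,.
\end{equation}
The evacuated parts have been moved at least $2r$ away from the axis, in label space. So only the floor and the $j$th packet are present in $X(t,\mathcal C_j)$.

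\begin{lemma}[Estimates on the perturbation]\label{lem:est}
For suitable $P$, $k$ and $r$,
\begin{gather}
\tilde\rho\le\rho+\eta_0\,,\qquad\|\tilde\rho^\beta-\rho^\beta\|_{H^1}\le\eta_0\,,\label{eq:est1}\\
\tilde\rho^{2\beta}|\nabla\tilde u|+|\Pi|\le C\,,\label{eq:est2}\\
\|\tilde\rho\tilde u-\rho u\|_{L^1}+\Big|\int_{\tube(t)}\tilde\rho|\tilde u|^2\,dx-\sum_j\kappa|\partial_sB_j|^2\Big|\le Cr\,.\label{eq:est3}
\end{gather}
\end{lemma}

\begin{proof}
\emph{The density.} The floor, the ambient fluid and the parts with $\theta_p=0$ have total density at most $\rho$. The parts with $\theta_p=1$ have pairwise disjoint supports. In each tube at most one part is in transit. Each part has density at most $C_*/P$. By \eqref{eq:omega}, $\tilde\rho\le\rho+2C_*/P+\eta_0/2$, and we choose $P$ accordingly.

For the floor and the packets, $|\nabla\rho_c^\beta|\le C_*$. For the other components, $|\nabla\rho_c^\beta|$ is bounded by $C_*(1+\sum_j|\nabla q_j|)\circ Y_c^{-1}$. Indeed, $\Theta^\beta$ and $(1-\Theta)^\beta$ are Lipschitz, and $(1-\delta)\psi_j\sigma-\sigma_j\ge\sigma/4$ on the core. By \eqref{eq:cap} and \eqref{eq:thin},
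\begin{equation}\label{eq:gradc}
\sum_c\|\nabla\rho_c^\beta\|_{L^\infty}\le\frac Cr\,,\qquad\sum_c\|\nabla\rho_c^\beta\|_{L^2(\tube(t))}\le C'k^{-1/2}+Cr\,,
\end{equation}
where $C'$ depends on $N$ and $P$ but not on $k$. Together with \eqref{eq:mix3} and \eqref{eq:local}, this gives \eqref{eq:est1} for $k$ large and then $r$ small.

\emph{The velocity gradient away from fast packets.} Suppose that $t\notin J_1$, or that all $\rho_j$ vanish at $(t,x)$. Put $w_c=v_c-u$. Then
\[
\nabla\tilde u=\nabla u+\sum_c\big(\varphi_c\nabla w_c+w_c\otimes\nabla\varphi_c\big)\,.
\]
A component with $\rho_c(t,x)=0$ contributes nothing, since $\varphi_c\ge0$ then has a minimum at $x$. We claim that every other component satisfies
\begin{equation}\label{eq:wc}
|w_c|\le Cr\,,\qquad|\nabla w_c|\le C\,.
\end{equation}
For the floor and the ambient fluid, $w_c=0$. For an evacuated part, $w_c=3rp\,\theta_p'\,(\nabla Xe_j)\circ X^{-1}$. For a packet with $t\notin J_1$,
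\[
v_j(t,x)=u(t,b_j)+\tau'\big(u(\tau,x-b_j+X(\tau,y_j))-u(\tau,X(\tau,y_j))\big)\,,
\]
and $|x-b_j|\le C_*r'\le C_*r$ on its support. This proves \eqref{eq:wc}. Now \eqref{eq:mix3} and \eqref{eq:gradc} give $\tilde\rho^\beta|\nabla\tilde u|\le C$. Also $|\Pi|\le C$, by \eqref{eq:mix2} with $v=u$.

\emph{The velocity gradient on a fast packet.} Suppose that $t\in J_1$ and $\rho_j(t,x)>0$. Near $x$,
\[
\tilde\rho=\delta\rho+\rho_j\,,\qquad\tilde u=\dot b_j+\varphi\,(u-\dot b_j)\,,\qquad\varphi=\delta\rho/\tilde\rho\,,
\]
and $|u-\dot b_j|\le C\omega$. By \eqref{eq:omega},
\[
|\nabla\varphi|=\varphi\,\Big|\frac{\rho_j}{\tilde\rho}\frac{\nabla\rho}\rho-\frac{\nabla\rho_j}{\tilde\rho}\Big|\le C\varphi\,\tilde\rho^{-\beta}\,.
\]
Hence $\tilde\rho^{2\beta}|\nabla\varphi|\le C\varphi\tilde\rho^\beta=C\varphi^{1-\beta}(\delta\rho)^\beta\le C\delta^\beta$. It follows that $\tilde\rho^{2\beta}|\nabla\tilde u|\le C+C\omega\delta^\beta$. By \eqref{eq:mix2} with $v=\dot b_j$, we also have $|\Pi|\le C\delta\omega^2$. In view of \eqref{eq:delta}, \eqref{eq:est2} follows.

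\emph{Momentum and kinetic energy.} All components other than the packets have bounded density and velocity. Their contributions to integrals over $\tube(t)$ are $O(r^2)$, as is that of $\Pi$. A packet has mass $\kappa\omega^{-2}$ and speed $O(\omega)$, so $\int\rho_j|v_j|=O(\omega^{-1})$. By \eqref{eq:bj} and \eqref{eq:rigid},
\[
\int\rho_j|v_j|^2\,dx=\kappa|\partial_sB_j|^2+O(\omega^{-1})
\]
for $t\in J_1$. The same holds for $t\notin J_1$, where $v_j$ is bounded and $\partial_sB_j=0$. Since $\omega\ge1/r$, \eqref{eq:est3} follows from \eqref{eq:mix2}.
\end{proof}

\subsection{The new equation}
Let $\tilde S$ be the viscous stress of $(\tilde\rho,\tilde u)$. Combining \eqref{eq:mix1} with \eqref{eq:sub} gives
\begin{equation}\label{eq:new}
\partial_t(\tilde\rho\tilde u)+\Div(\tilde\rho\tilde u\otimes\tilde u)+\nabla\tilde\rho^\gamma-\Div\tilde S=-\Div R+\Phi+\Div Z_1\,,
\end{equation}
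where
\[
\Phi=\sum_c\rho_cA_c-\rho(\partial_tu+u\cdot\nabla u)\,,\qquad Z_1=(\tilde\rho^\gamma-\rho^\gamma)\Id-\Pi-(\tilde S-S)\,.
\]
Both $\Phi$ and $Z_1$ are smooth, and they vanish wherever \eqref{eq:local} applies.

\section{Stress Estimates}

\subsection{Oscillation error}
Recall that $A_c=\partial_t^2Y_c\circ Y_c^{-1}$. This is bounded by $C$, except for the packets at times in $J_1$. For these, \eqref{eq:bj} and \eqref{eq:rigid} give
\[
\rho_jA_j=f_j\,\vartheta_{r'}(\cdot-b_j)+O\big(\omega^{-1}(r')^{-3}\big)\,.
\]
Thus at all times $\Phi-\sum_jf_j\vartheta_{r'}(\cdot-b_j)$ is bounded by $C$ and supported in $\tube(t)$. Its $L^4$ norm is at most $Cr^{1/2}$. Define
\[
K=\sum_j\big(K[f_j,F]*\vartheta_{r'}\big)(\cdot-b_j)\,.
\]
This tensor is smooth and vanishes for $t\notin J_1$. By Lemma~\ref{lem:point} and \eqref{eq:avg2},
\begin{equation}\label{eq:K}
K\ge0\,,\qquad\|K\|=3NhF\le\eta_0\,,
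\end{equation}
and
\[
\sum_jf_j\vartheta_{r'}(\cdot-b_j)=-\Div K+\sum_j\big(G[f_j,F]*\vartheta_{r'}\big)(\cdot-b_j)\,.
\]
Removing the convolution from the last sum changes it by at most $Cr'$ in $L^\infty$. By \eqref{eq:avg1} we conclude that
\begin{equation}\label{eq:Phi}
\Phi=\Div(\Sigma-K)+\Phi_1\,,\qquad\|\Phi_1\|_{L^4}\le\eta_0+Cr^{1/2}\le2\eta_0\,.
\end{equation}
The field $\Phi_1$ is smooth and compactly supported in $\Int J\times\T^3$.

\subsection{Mean momentum error}
The field $\Phi_1$ need not have zero mean, because the perturbation may move the center of mass. Lift all the flows to $\R^3$, let $M=\int\sigma$, and set
\[
\zeta(t)=\frac1M\sum_c\int_{\T^3}\big(Y_c(t,y)-X(t,y)\big)\,\sigma_c(y)\,dy\,.
\]
The integrands are periodic, and $\zeta$ is compactly supported in $\Int J$. Moreover,
\[
M\zeta'=\int(\tilde\rho\tilde u-\rho u)\,dx\,,\qquad M\zeta''=\int\Phi\,dx=\int\Phi_1\,dx\,.
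\]
By \eqref{eq:est3} and \eqref{eq:Phi},
\begin{equation}\label{eq:zeta}
|\zeta|+|\zeta'|\le Cr\,,\qquad|\zeta''|\le C_*\eta_0\,.
\end{equation}
The field $\Phi_1-\tilde\rho\zeta''$ has zero mean. Put $Z_2=\mathcal R(\Phi_1-\tilde\rho\zeta'')$. By \eqref{eq:R} and \eqref{eq:est1},
\[
[Z_2]\le3\|Z_2\|_{L^\infty}\le C_*\eta_0\,.
\]

\subsection{Viscous and pressure errors}
Since $\alpha>2\beta$ and $\tilde\rho\le C_*$, assumption \eqref{eq:visc} gives $|\tilde S|\le C_*\tilde\rho^{2\beta}|\nabla\tilde u|$. By Lemma~\ref{lem:est}, $|Z_1|\le C$. As $Z_1$ is supported in $\tube(t)$, \eqref{eq:thin} gives $[Z_1]\le Cr\le\eta_0$.

Let $Z=Z_1+Z_2$, and let $Q$ be its majorant from Lemma~\ref{lem:major}. Then $Q-Z\ge0$ and $\|Q-Z\|\le2\|Q\|\le C_*\eta_0$. Define
\[
\tilde R=R-\Sigma+K+Q-Z\,.
\]
Since $\Sigma\le R/2$, \eqref{eq:K} gives
\begin{equation}\label{eq:Rtilde}
\tilde R\ge\tfrac12R\,,\qquad\big|\,\|\tilde R\|-\|R\|+\|\Sigma\|\,\big|\le C_*\eta_0\,.
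\end{equation}
By \eqref{eq:Phi}, the right side of \eqref{eq:new} equals $-\Div\tilde R+\tilde\rho\zeta''$.

\subsection{Parameters and conclusion}\label{ss:param}
We record the choices in \eqref{eq:order}.
\begin{enumerate}
\item[(1)] The numbers $\ell$, $h$, $N$ and the points $(y_j,i_j,s_j)$ are given by Lemma~\ref{lem:avg}.
\item[(2)] The integer $P$ satisfies $2C_*/P\le\eta_0/2$.
\item[(3)] The number $k$ satisfies $C'k^{-1/2}\le\eta_0/2$, with $C'$ from \eqref{eq:gradc}.
\item[(4)] The radius $r\le1$ makes the tubes disjoint and satisfies $Cr^{1/2}\le\eta_0/2$ for each of the finitely many constants $C$ in the proof.
\item[(5)] The numbers $r'$, $\omega$, $\delta$ satisfy \eqref{eq:inside}, \eqref{eq:omega}, \eqref{eq:delta}, in this order.
\end{enumerate}
The constants $C$ do not depend on $r,r',\omega,\delta$, so there is no circularity. Only $\eta_0$ is still free.

\begin{proof}[Proof of Proposition~\ref{prop:main}]
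We pass to an accelerated frame:
\[
\hat\rho(t,x)=\tilde\rho(t,x+\zeta)\,,\qquad\hat u(t,x)=\tilde u(t,x+\zeta)-\zeta'\,,\qquad\hat R(t,x)=\tilde R(t,x+\zeta)+c(t)\Id\,.
\]
Here $c(t)$ is defined by requiring \eqref{eq:stepb}; it is smooth and compactly supported in $\Int J$. The change of frame preserves the continuity equation and removes the force $\tilde\rho\zeta''$. Hence $(\hat\rho,\hat u,\hat R)$ is a smooth solution of \eqref{eq:sub} with positive density, and it equals $(\rho,u,R)$ for $t\notin J$.

By \eqref{eq:local}, \eqref{eq:thin}, Lemma~\ref{lem:est} and \eqref{eq:avg2},
\begin{gather*}
\dd_0(\tilde U,U)\le C_*\eta_0\,,\qquad\big|E(\tilde U)-E(U)-\tfrac12\|\Sigma\|\big|\le C_*\eta_0\,,\\
\|\sqrt{\tilde\rho}\,\tilde u-\sqrt\rho\,u\|_{L^2}^2\le2\int_{\tube(t)}\big(\tilde\rho|\tilde u|^2+\rho|u|^2\big)\,dx\le2\|\Sigma\|+C_*\eta_0\,.
\end{gather*}
The norms are translation invariant and $U$ is smooth. By \eqref{eq:zeta}, the same bounds therefore hold for $\hat U$, with a larger $C_*$. Comparing the energy bound with \eqref{eq:Rtilde} gives $|c(t)|\le C_*\eta_0$.

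The smallest eigenvalue of $R$ on $J\times\T^3$ is positive. Choose $\eta_0$ so that $C_*\eta_0$ is small compared with this eigenvalue and with $\eta$. Then \eqref{eq:Rtilde} shows that $\hat R$ is positive definite, and \eqref{eq:stepa} holds. Since $\|\Sigma\|=\frac12\chi^2\|R\|$, both inequalities in \eqref{eq:stepc} hold as well.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:cont}}\label{app:cont}

Write $V=\sqrt\rho\,u$, $W=\rho^{2\beta}\nabla u$ and $\Xi=\nabla\rho^\beta$. We use one elementary fact. If $0\le\rho_l\le M$, $\rho_l\to\rho$ in measure, $f_l\to f$ in $L^2$, and $g\in C([0,M])$, then $g(\rho_l)f_l\to g(\rho)f$ in $L^2$.

Each quantity in the lemma is a sum of terms of the form $g(\rho)$ times at most two factors among $V$, $W$, $\Xi$, with $g$ continuous on $[0,M]$. For $S$ and $\D$ the coefficients are $\mu\rho^{-2\beta}$, $\lambda\rho^{-2\beta}$, $\mu\rho^{-4\beta}$ and $\lambda\rho^{-4\beta}$. They are continuous at $0$ because $4\beta<\alpha$.

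In the BD case $\alpha\ge\frac12+\beta$. Integrating the trace of \eqref{eq:product} with $a=\alpha$ gives $\int u\cdot\nabla\mu=-\int\mu\Div u$. Hence
\[
\B-E=\int\frac{2\nu^2\alpha^2}{\beta^2}\rho^{2\alpha-1-2\beta}|\Xi|^2-2\nu\rho^{\alpha-2\beta}\tr W\,dx\,.
\]
The second term of $\D_B$ is a multiple of $\int\rho^{\gamma+\alpha-1-2\beta}|\Xi|^2$. All these exponents are nonnegative, and $V$ does not occur in $\D$, $\D_B$ or $\B-E$. This proves the continuity statements.

Finally, \eqref{eq:product} reads
\[
\nabla\big(\rho^{a-1/2}V\big)=\rho^{a-2\beta}W+\frac a\beta\,\rho^{a-\beta-1/2}\,V\otimes\Xi\,.
\]
It passes to the limit along a $\dd$-Cauchy sequence in $\X_M$. If the limit density is positive almost everywhere, then $u=\rho^{-1/2}V$ and $\nabla u=\rho^{-2\beta}W$ define the limit state. \qed

\section{Proof of Lemma~\ref{lem:la}}\label{app:la}

Let $\epsilon_1,\epsilon_2,\epsilon_3$ be the standard basis. As $v$ runs over the nine vectors $\epsilon_i$ and $\epsilon_i\pm\epsilon_j$ with $i<j$, the tensors $v\otimes v$ span the symmetric matrices, and their sum is $5\Id$. Thus every symmetric matrix near $\Id$ is a combination of them, with positive coefficients that are affine functions of the matrix. Conjugating by $H_0^{1/2}$ gives the same statement near any $H_0\in\mathcal K$, with the vectors $H_0^{1/2}v$.

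Cover $\mathcal K$ by finitely many such neighborhoods. Choose smooth functions $\phi_l$, compactly supported in them, with $\sum_l\phi_l^2=1$ on $\mathcal K$. Normalize the vectors, and let the $\gamma_i$ be the products of the $\phi_l$ with the square roots of the corresponding coefficients. \qed

\end{document}
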